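\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{definition}{Definition}
\newtheorem*{thm}{Main Theorem}

\title{On the topological rigidity of natural extensions of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The natural extension of a rational map is the space of its backward orbits. We classify these spaces up to homeomorphism for topological Collet--Eckmann maps with connected Julia set, in every degree and allowing recurrent or dense critical orbits. Once the attracting basins are normalized and the power, Chebyshev and Latt\`es maps are set aside, two natural extensions are homeomorphic if and only if the maps have iterates of the form $R_2\circ R_1$ and $R_1\circ R_2$, with both factors rational or both anti-rational.
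\end{abstract}

\tableofcontents

\section{Introduction}

The backward orbits of a rational map $f$ form a compact space $\NN_f$, the \emph{natural extension}, on which $f$ lifts to a homeomorphism $\hat f$. From this space Lyubich and Minsky \cite{LM} built laminations that play for $f$ the role of the hyperbolic 3-manifold of a Kleinian group. The analogy suggests a question of Mostow type. If we forget $\hat f$ and the conformal structure, and keep only the topology of $\NN_f$, how much of $f$ can be recovered?

The known answers concern quadratic polynomials. Cabrera \cite{C} proved that a superattracting parameter is determined by the oriented topology of the regular leaf space $\RR_f\subset\NN_f$, and extended his argument to non-real convex cocompact parameters. Cabrera and Kawahira \cite{CK} recovered the combinatorics of infinitely renormalizable parameters with a priori bounds. These proofs use external rays, and they take place in spaces that are laminations outside a small set. A general rational map has no external rays, and if one critical orbit is dense then no open subset of $\NN_f$ is a lamination.

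We answer the question for \emph{topological Collet--Eckmann} (TCE) maps with connected Julia set. The TCE class contains the hyperbolic, postcritically finite, convex cocompact and Collet--Eckmann maps. In every degree it contains a set of positive measure of maps whose Julia set is the whole sphere \cite{As}. Call such a map \emph{centered} if its Julia set is connected and every critical point in the Fatou set has a finite orbit. Call it \emph{exceptional} if it is conjugate to a power, Chebyshev or Latt\`es map.

\begin{thm}
Let $f$ and $g$ be centered TCE rational maps, neither of them exceptional. The following are equivalent.
\begin{enumerate}
\item $\NN_f$ and $\NN_g$ are homeomorphic.
\item For some $p,q\ge1$, the homeomorphisms $\hat f^p$ and $\hat g^q$ are topologically conjugate.
\item For some $p,q\ge 1$ there are maps $R_1,R_2$, both rational or both anti-rational, such that
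\[ f^p=R_2\circ R_1,\qquad g^q=R_1\circ R_2 .\]
\end{enumerate}
\end{thm}

Centering is only a normalization: every TCE map with connected Julia set has the same natural extension as a centered one (Proposition~\ref{center}). Exceptional maps must be excluded. For instance, the natural extensions of $z^6$ and $z^{12}$ are suspensions of the same solenoid, although no two iterates have equal degree.

\medskip
The paper is organized as follows.

In Section 2 we recall two rigidity theorems, estimate the pullbacks of small disks, and show that the curves $g^i(z)=g^i(w)$ eventually acquire no new components of genus zero or one.

In Section 3 we characterize the attracting cycles in terms of the topology of $\NN_f$. We then modify any homeomorphism so that it is periodic along the solenoidal cones at these cycles. This step is empty when the Julia set is the sphere.

Section 4 contains the main topological argument. By continuity, the $m$-th coordinate of the image of a backward orbit is almost a function of its $n$-th coordinate, provided $n$ is large. We prove that it suffices for $(\deg f)^n$ to be a fixed multiple of $(\deg g)^m$. No local product structure is needed. We use instead that small disks do not disconnect the sphere, and that a surface of bounded genus cannot map with large degree to a surface of genus at least two.

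In Section 5 we show that the resulting maps of the sphere have bounded Dirichlet energy. They subconverge to a semiconjugacy between iterates, and this gives the Main Theorem. We end with consequences for regular leaf spaces and for polynomials, including the real convex cocompact parameters left open in \cite{C}.

There are parallel results in real dynamics: the solution of Ingram's conjecture for tent maps \cite{BBS}, and the rigidity of substitution tiling spaces \cite{BS,Kw}. From the latter we borrow the plan of conjugating a homeomorphism by large powers of the dynamics and applying the pigeonhole principle. Section 4 plays the part that recognizability \cite{Mo} plays for substitutions. The study of iterates through the genus of fiber products follows Pakovich \cite{Pa1}.

\section{Basic theory}

We regard the Riemann sphere $S$ as the unit sphere in $\mathbb R^3$, with distance $|z-w|$. If $B$ is a round disk, $sB$ is the concentric disk with $s$ times the radius. A \emph{pullback of order $n$} of a connected open set is a component $W$ of its preimage under $f^n$, and $\deg W$ is the degree of $f^n$ on $W$. The letter $C$ denotes constants that may change from line to line.

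\subsection{Topological Collet--Eckmann maps}

\begin{definition}
A rational map $f$ of degree $d\geq2$ is \emph{TCE} if there are $r_0>0$, $C$ and $\lambda>1$ such that, for every $z\in J_f$, all pullbacks of order $n$ of $B(z,r_0)$ have diameter at most $C\lambda^{-n}$.
\end{definition}

See \cite{PRS} for equivalent definitions. A TCE map has no indifferent cycles and no rotation domains. Unless we say otherwise, \emph{all maps below are centered and TCE}.

The attracting cycles of such a map are superattracting. Each Fatou component $U$ has a B\"ottcher coordinate $\zeta_U:U\to\mathbb D$, and in these coordinates $f$ is a power map up to rotation \cite[\S9]{Mi}. We call $\zeta_U^{-1}(0)$ the \emph{center} of $U$. Let $A=A_f$ be the set of attracting periodic points, and let $\DD=\DD_f$ be the union of the disks $\{|\zeta_U|<1/2\}$ over the periodic components $U$. Then $f(\DD)\subset\DD$.

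\begin{theorem}\label{rigid}
If $g$ is not a Latt\`es map and is conjugate to a rational map by an orientation preserving homeomorphism, then the two maps are M\"obius conjugate.
\end{theorem}

This combines known results. Przytycki and Rohde \cite{PR} replace the conjugacy by a quasiconformal one. There is no invariant line field on $J_g$; see \cite{PR,Ha}. Since no critical point in the Fatou set has an infinite orbit, the Teichm\"uller space of $g$ is a point \cite[\S6]{MS}.

We need Levin's theorem \cite{Le} in the form given in \cite[\S2.3]{DFG}.

\begin{theorem}[Levin]\label{levin}
Let $g$ be a non-exceptional rational map, $\mu$ its measure of maximal entropy, and $B$ a disk meeting $J_g$. Only finitely many holomorphic maps $\sigma:B\to S$ satisfy $\sigma^*\mu=\mu$.
\end{theorem}

\subsection{Pullbacks of small disks}

Disks that contain a point of $A$ do not shrink under pullback, so we measure sets relative to their distance from $A$. Put $\rho(z)=\min\{1,\operatorname{dist}(z,A)\}$, with $\rho\equiv1$ if $A$ is empty. For $z\notin A$ let $D(z,\delta)=B(z,\delta\rho(z))$. The \emph{size} $\|E\|$ of a set $E$ is the least $\delta\in[0,\infty]$ such that $|z-w|\le\delta\rho(z)$ for all $z,w\in E$. A set of finite size that meets $A$ is a single point.

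\begin{lemma}\label{shrink}
There are $\delta_0>0$, $C$, $\lambda>1$ and an increasing function $\omega$, with $\omega(\delta)\to0$ as $\delta\to0$, with the following property. If $\delta\le\delta_0$, every pullback $W$ of order $n$ of a disk $D(z,\delta)$ is a topological disk, and $\|W\|\le\min\{\omega(\delta),C\lambda^{-n}\}$.
\end{lemma}

\begin{proof}
Let $W_0,\dots,W_n=W$ be the successive pullbacks. Let $t$ be the last index for which $W_t$ meets $\DD$, or $t=0$ if there is none. Near $\DD$, size is comparable to diameter in the coordinate $\log\zeta_U$, and pulling back divides this diameter by the local degree. Hence $\|W_t\|\le C\delta\lambda^{-t}$ for some $\lambda>1$.

Suppose $t<n$. After a bounded number of further steps the pullback lies in a disk of radius $r_0$ centered on $J_f$, so $\diam W\le C\lambda^{-(n-t)}$. Also, the Fatou components with their centers removed cover one another, and their hyperbolic metrics dominate a fixed multiple of the spherical metric. This gives $\diam W\le C\lambda^{-t}$. Outside $\DD$ size is comparable to diameter, so the two estimates give the exponential bound with a smaller $\lambda$.

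For bounded $n$ the size tends to zero uniformly with $\delta$, which gives $\omega$. Finally, if $\delta_0$ is small then each $W_j$ contains at most one critical value of $f$, so by induction each $W_j$ is a disk.
\end{proof}

For a disk $B$ put
\[ \Sigma_n(B)=\sum_W\deg W\,(\diam W)^2, \]
where $W$ runs over the pullbacks of order $n$ of $B$. This quantity increases with $B$. Related sums are estimated in \cite{RS}.

\begin{lemma}\label{area}
Fix $\delta\le\delta_0/2$. Let $D_j=D(z_j,\delta)$ be disks such that the disks $2D_j$ have bounded overlap. Then $\sup_n\sum_j\Sigma_n(D_j)<\infty$.
\end{lemma}

\begin{proof}
Let $B^*$ be a disk as in Lemma~\ref{shrink}, let $B=sB^*$ with $s\le1/2$, and let $W^*$ be a pullback of $B^*$ of degree at most $k$. Then the pullbacks $W\subset W^*$ of $B$ satisfy
\begin{equation}\label{koebe}
\sum_{W\subset W^*}\deg W\,(\diam W)^2\le C_k\,s^{2/k}\area(W^*).
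\end{equation}
Indeed, after uniformization the map $W^*\to B^*$ is a Blaschke product of degree at most $k$. So each $W$ has hyperbolic diameter at most $C_ks^{1/k}$ in $W^*$, and Koebe's theorem applies.

All but finitely many disks $2D_j$ are close to $A$ and contain no postcritical point. By \eqref{koebe} with $k=1$, their total contribution is bounded. It remains to bound $\Sigma_n(D_j)$ for a single $j$.

We first claim that, for some $\alpha>0$ and all small $\eps$,
\begin{equation}\label{crit}
\Sigma_n(B(c,\eps))\le\eps^\alpha\quad\text{for all $n$ and all critical points }c\in J_f .
\end{equation}
Put $B^*=B(c,\sqrt\eps)$ and $t=\lfloor2\log(1/\eps)/\log\lambda\rfloor$. An iterate of order comparable to $\log(1/\eps)$ maps $B^*$ into a disk of radius $r_0$ centered on $J_f$. Hence all pullbacks of $B^*$ have diameter at most $C\eps^\beta$, for some $\beta>0$.

On the other hand, there is $\Lambda$ such that $|f^l(c')-c'|\ge\Lambda^{-l}$ for every critical point $c'\in J_f$ and every $l\ge1$. Otherwise $f^l$ would map a small disk about $c'$ into itself; see \cite{Pr}. So, in a chain of successive pullbacks of $B^*$, two visits to the same critical point are at least $C^{-1}\log(1/\eps)$ steps apart. Therefore the pullbacks of order at most $t$ have degree at most some $k$ independent of $\eps$.

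We prove \eqref{crit} by induction on $n$, with $\alpha=1/(2k)$. The chains that meet no critical point after step $t$ contribute at most $C\eps^{2\alpha}$, by \eqref{koebe}. Any other chain meets a critical point $c'\in J_f$ at a first step $l>t$. For each $l$ there are at most $2d-2$ such pullbacks of order $l$. Each has degree at most $dk$ and lies in $B(c',C\lambda^{-l})$. By induction, these chains contribute at most
\[ C\sum_{l>t}\lambda^{-\alpha l}\le C\eps^{2\alpha}. \]
The constants do not depend on $n$ or $\eps$, so \eqref{crit} follows for small $\eps$.

Now apply the same decomposition to $B^*=2D_j$, with $t$ a large constant. The critical points met after step $t$ lie in $J_f$, because the others fall into $A$ in bounded time. So \eqref{koebe} and \eqref{crit} bound $\Sigma_n(D_j)$.
\end{proof}

\subsection{Fiber products of iterates}

The next lemma is the only place, besides Theorem~\ref{rigid}, where exceptional maps are excluded. Levin's theorem is used in a similar way in \cite{DFG}.

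\begin{lemma}\label{genus}
If $g$ is not exceptional, there is $i\ge1$ with the following property. Every irreducible component of the curve $g^i(z)=g^i(w)$ that is not contained in the curve $g^{i-1}(z)=g^{i-1}(w)$ has geometric genus at least $2$.
\end{lemma}

\begin{proof}
Otherwise, for each $i$ there is such a component $\Gamma_i$ of genus at most $1$. These curves are distinct. Let $e$ be the degree of the coordinate $z$ on the normalization of $\Gamma_i$. This function has at most $2e$ critical points.

Fix five disjoint disks centered on $J_g$. A component of degree $k\ge2$ over one of them contains at least $k-1\geq k/2$ critical points. So such components account for at most $4e$ of the $5e$ sheets. Hence $\Gamma_i$ contains the graph of a holomorphic map $\sigma_i$ defined on one of the five disks. Since $g^i\circ\sigma_i=g^i$, we have $\sigma_i^*\mu=\mu$. The maps $\sigma_i$ are distinct, which contradicts Theorem~\ref{levin}.
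\end{proof}

\section{Inverse limits}

We write
\[ \NN_f=\{x=(x_0,x_1,\dots):f(x_{n+1})=x_n\},\qquad \pi_n(x)=x_n, \]
so that $\pi_{n+1}\circ\hat f=\pi_n$. The projections are open maps. The space $\NN_{f^p}$ is identified with $\NN_f$ by keeping every $p$-th coordinate.

For $a\in A$, let $\hat a$ be the periodic backward orbit starting at $a$, and let $\hat A$ be the set of these points. The sets $\pi_n^{-1}(\DD)$ form a basis of neighborhoods of $\hat A$.

\subsection{Connected subsets}

A compact set in $S$ is \emph{full} if its complement is connected.

\begin{lemma}\label{conn}
(a) Let $Q_0$ be open and connected, and let $Q_{n+1}$ be a component of $f^{-1}(Q_n)$ for each $n$. Then $K=\{x:x_n\in Q_n\text{ for all }n\}$ is connected.

(b) There is $\eta_0>0$ such that $\pi_m^{-1}(S\setminus\Sigma)$ is connected for all $m$, whenever $\Sigma$ is a finite union of disjoint full continua of diameter at most $\eta_0$.
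\end{lemma}

\begin{proof}
(a) Let $P$ be the countable set of critical values of the iterates. Paths in $Q_0\setminus P$ lift to $K$. Loops based at $z\in Q_0\setminus P$ act transitively on $f^{-n}(z)\cap Q_n$ for every $n$. A nonempty open and closed subset of $K$ contains a cylinder in the fiber over some such $z$, and is invariant under path lifting. It therefore contains all points of $K$ over $Q_0\setminus P$, and these are dense in $K$.

(b) Each continuum lies in a component of $\DD$ or in a disk $D(z,\delta_0)$, and all pullbacks of these are disks. By the maximum principle its preimages are full. So $f^{-n}(S\setminus\Sigma)$ is connected for every $n$, and (a) applies.
\end{proof}

\subsection{Centers}

The following is an extension of \cite[Lemma 11.1]{LM} and of its use in \cite{C}.

\begin{proposition}\label{center}
Let $f$ be any TCE map with connected Julia set. There is a centered TCE map $f_0$, quasiconformally conjugate to $f$ near the Julia set, such that $\NN_{f_0}$ is homeomorphic to $\NN_f$.
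\end{proposition}

\begin{proof}
The Fatou components are disks, so the standard surgery applies; see \cite[VI.5]{CG} and \cite{McM}. One chooses a finite union $K$ of closed Jordan disks in distinct Fatou components, containing the attracting cycles and the critical points of the Fatou set, with $f(K)\subset\operatorname{int}K$. One changes $f$ only inside $K$, sending each disk into the same disk as before. The new map $F$ is quasiconformally conjugate to a centered map $f_0$. Quasiconformal maps are H\"older, so $f_0$ is TCE.

A point of $\NN_f\setminus\hat A$ eventually leaves $K$ and does not return. Send it to the backward orbit of $F$ with the same tail. This is a homeomorphism between the complements of the attracting cycles. It preserves the condition that the $n$-th coordinate lie in a given component of $K$, so it extends to a homeomorphism $\NN_f\to\NN_F$.
\end{proof}

\subsection{Irregular points}

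A point $x$ is \emph{regular} if the pullbacks along $x$ of some disk about $x_0$ eventually contain no critical point. The regular points form the \emph{regular leaf space} $\RR_f$.

\begin{proposition}\label{cycles}
Every homeomorphism $\NN_f\to\NN_g$ sends $\hat A_f$ onto $\hat A_g$.
\end{proposition}

\begin{proof}
We first show that $x$ is regular if and only if it has an open neighborhood whose component through $x$ is a surface. Let $D_n$ be the pullbacks along $x$ of a small disk about $x_0$. By Lemma~\ref{conn}, the component through $x$ of $\pi_N^{-1}(D_N)$ is $K=\varprojlim D_n$. If $x$ is regular, $K$ is a disk.

Conversely, suppose $x$ has a neighborhood as above. For suitable $D_0$ and $N$, the set $\pi_N^{-1}(D_N)$ lies in it, so $K$ is a connected surface. Then the \v Cech group $H^2_c(K)=\varinjlim H^2_c(D_n)$ is cyclic. This forces $f:D_{n+1}\to D_n$ to have degree one for all large $n$.

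It now suffices to show that $\hat A$ is the set of isolated points of $\NN_f\setminus\RR_f$. Over the Fatou set the only irregular points are those of $\hat A$. Let $x$ be irregular with $x_0\in J_f$. Some critical point $c\in J_f$ lies in infinitely many $D_n$, however small $D_0$ is. Since $\diam D_n\to0$, the point $c$ is recurrent. It is not periodic, so $x_n=c$ for at most one $n$. Hence every neighborhood of $x$ contains a set $\pi_{n_1}^{-1}(B_1)$, where $B_1$ is a closed disk centered at $c$ and $x_{n_1}\notin B_1$.

By recurrence we can choose $n_1<n_2<\cdots$ and closed disks $B_k$ centered at $c$ such that
\[ f^{n_{k+1}-n_k}(B_{k+1})\subset B_k,\qquad \diam f^{n_k}(B_k)\to0. \]
A point $x'$ of $\bigcap_k\pi_{n_k}^{-1}(B_k)$ is irregular, because the pullback along $x'$ of any disk about $x'_0$ contains $B_k$ at step $n_k$ for all large $k$. Since $x'\ne x$, the point $x$ is not isolated.
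\end{proof}

\subsection{Solenoidal cones}

Let $a\in A$ lie in the Fatou component $U$. The \emph{height} of a point $x\in\pi_0^{-1}(U)$ is $-\log|\zeta_U(x_0)|\in(0,\infty]$. Moving all coordinates along internal rays defines maps $\Phi_s$ that add $s$ to the height. As $s\to\infty$ they converge to a retraction $\tau$ of $\pi_0^{-1}(U)$ onto the totally disconnected set $\pi_0^{-1}(a)$. The fibers of $\tau$ are the components of $\pi_0^{-1}(U)$. The fiber over $\hat a$ is a solenoidal cone, and the other fibers are disks.

Given an open and closed neighborhood $T$ of $\hat a$ in $\pi_0^{-1}(a)$, let $N(\ell)$ be the set of points of $\tau^{-1}(T)$ of height at least $\ell$. As $T$ and $\ell$ vary, these compact sets form a basis of neighborhoods of $\hat a$.

\begin{definition}
A homeomorphism $H:\NN_f\to\NN_g$ is \emph{radial} if for every $\hat a\in\hat A_f$ there are $s,s'>0$ such that $H\circ\Phi_s=\Phi_{s'}\circ H$ near $\hat a$.
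\end{definition}

This property is preserved by taking inverses and by composing with powers of $\hat f$ and $\hat g$. The next proof is a version of the wrapping trick of geometric topology; compare \cite{EK}.

\begin{proposition}\label{radial}
If $\NN_f$ and $\NN_g$ are homeomorphic, there is a radial homeomorphism between them.
\end{proposition}

\begin{proof}
We modify a homeomorphism $h$ in a small neighborhood of each $\hat a$. Put $\hat a'=h(\hat a)\in\hat A_g$, and use primes for the objects attached to $\hat a'$.

Choose $N(\ell_1)$ so small that its image lies in the domain of $\tau'$. By connectedness, $h$ sends each fiber of $\tau$ in $N(\ell_1)$ into a fiber of $\tau'$. The same holds for $h^{-1}$ near $\hat a'$. So, after shrinking $T$ and $T'$, the map $\tau'\circ h$ is a homeomorphism $T\to T'$.

Choose successively $\ell_1'$, $\ell_2>\ell_1+2$ and $\ell_2'>\ell_1'+1$ such that
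\[ N'(\ell_1')\subset hN(\ell_1+2),\qquad hN(\ell_2)\subset N'(\ell_1'+1),\qquad N'(\ell_2')\subset hN(\ell_2+1). \]
To do so, first arrange these inclusions with room to spare on the two solenoidal cones, which shrink to their vertices as the height grows. By compactness they then hold on all fibers, once $T$ and $T'$ are shrunk further.

We use two homeomorphisms that change only heights. The first, $\xi$, is supported in the part of $N(\ell_1)$ of height at most $\ell_2+1$. It sends height $\ell_1+1$ to $\ell_1+2$, and height $\ell_1+2$ to $\ell_2$. The second, $\xi'$, is supported in $N'(\ell_1')$ and equals $\Phi_{s'}$ on $N'(\ell_1'+1)$, where $s'=\ell_2'-\ell_1'$.

Put $\gamma=\xi'h\xi h^{-1}$ and $P=hN(\ell_1+1)$. Then $\gamma$ preserves the fibers of $\tau'$, and $\gamma h=h\Phi_1$ at height $\ell_1+1$. Moreover,
\[ \gamma(P)=hN(\ell_1+2),\qquad \gamma^2(P)\subset N'(\ell_2'),\qquad \gamma=\Phi_{s'}\ \text{ on }N'(\ell_2'). \]
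In particular the sets $\gamma^j(P)$ decrease to $T'$.

Define $H=h$ outside $N(\ell_1+1)$ and $H=\tau'h$ on $T$. On the points of $N(\ell_1+1)$ with height in $[\ell_1+1+j,\ell_1+2+j]$, $j\ge0$, define $H=\gamma^jh\Phi_{-j}$. This is a continuous bijection, hence a homeomorphism. It satisfies $H\Phi_1=\Phi_{s'}H$ on $N(\ell_1+3)$.
\end{proof}

\begin{lemma}\label{base}
Let $H$ be radial and $\eps>0$. There are $k,m_0$ and a continuous map $\varphi_0:S\to S$ such that:
\begin{enumerate}
\item $|\pi_{m_0}(Hx)-\varphi_0(x_k)|\le\eps\,\rho_g(\varphi_0(x_k))$ for all $x\in\NN_f$.
\item The set $A^*=\varphi_0^{-1}(A_g)$ is a finite set of centers, and $\varphi_0$ is smooth off $A^*$. Near each point of $A^*$ there are $t,t'>0$ with $\varphi_0(e^{-t}z)=e^{-t'}\varphi_0(z)$ in B\"ottcher coordinates.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $m_0$ so large that $\pi_{m_0}^{-1}(A_g)$ lies in the region where $H^{-1}$ is equivariant. There $H^{-1}$ matches the fixed points of the two flows. So $H^{-1}\pi_{m_0}^{-1}(A_g)$ is open and closed in $\pi_0^{-1}(A_f)$. For large $k$ it therefore equals $\pi_k^{-1}(A^*)$, with $A^*$ a finite set of centers.

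Put $E(z)=\pi_{m_0}H(\pi_k^{-1}(z))$. For large $k$ this is a point of $A_g$ when $z\in A^*$, and $E(e^{-t}z)=e^{-t'}E(z)$ near $A^*$. As $k\to\infty$, the sizes $\|E(z)\|$ tend to zero uniformly. Outside a fixed neighborhood of $H^{-1}\pi_{m_0}^{-1}(A_g)$ this is uniform continuity. Inside, every fiber of finite height is a translate of a fiber in a fixed compact fundamental domain, and translation changes sizes by at most a bounded factor. A partition of unity, chosen equivariantly near $A^*$, now gives $\varphi_0$.
\end{proof}

\section{Topology of inverse limits}

Let $d$ and $d'$ be the degrees of $f$ and $g$, and assume that $g$ is not exceptional. Let $H_1,H_2:\NN_f\to\NN_g$ be homeomorphisms. They are equal to a single $H$ everywhere except in one step of Section~\ref{final}. Define
\[ E_{n,m}(z)=\pi_mH_1(\pi_n^{-1}(z))\cup\pi_mH_2(\pi_n^{-1}(z)),\qquad e_{n,m}=\sup_z\|E_{n,m}(z)\|. \]
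Since $\pi_n$ is open, the compact set $E_{n,m}(z)$ depends continuously on $z$ in the Hausdorff metric. We have
\begin{equation}\label{equiv}
g^s(E_{n,m+s}(z))=E_{n,m}(z),\qquad E_{n+s,m}(z)\subset E_{n,m}(f^s(z)).
\end{equation}

If all the sets $E_{n,m}(z)$ have diameter at most a small $\eta$, there is a smooth map $\varphi:S\to S$ with $E_{n,m}(z)\subset B(\varphi(z),2\eta)$. We call $\varphi$ an \emph{approximation}. For a single homeomorphism and fixed $m$, arbitrarily good approximations exist once $n$ is large.

Nearby maps of $S$ have the same degree. So, by \eqref{equiv}, every approximation satisfies
\[ \deg\varphi=\kappa\,d^n/d'^{\,m}, \]
where $\kappa$ depends only on $H_1$. Composing $\varphi$ with a good approximation for $H_1^{-1}$ gives a map close to an iterate of $g$. Hence $\kappa\ne0$.

Our aim is to keep $n$ fixed and raise $m$ for as long as this degree is large. While $n$ is fixed we write $E_m$ and $e_m$.

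\subsection{One step}

\begin{lemma}\label{step}
There are $M$, $\eta>0$ and a round disk $K$, depending only on $g$, such that $2K$ contains no critical value of $g$ and the following holds. Suppose that all sets $E_m(z)$ have diameter at most $\eta$, and that $|\kappa|d^n\ge Md'^{\,m}$. If $E_m(z)$ meets $K$, then $E_{m+1}(z)$ lies in one component of $g^{-1}(2K)$.
\end{lemma}

\begin{proof}
Take $i$ from Lemma~\ref{genus}. Choose small open disks $\Delta_v$ about the critical values of $g^i$, and a disk $K$, so that $2K$ and the disks $4\Delta_v$ are disjoint. Let $\eta$ be much smaller than all their radii. Let $\varphi$ be an approximation transverse to the circles $\partial\Delta_v$.

By Lemma~\ref{conn}, the set
\[ \pi_nH_1^{-1}\pi_m^{-1}\Big(S\setminus\bigcup2\overline{\Delta}_v\Big) \]
is connected. It lies in $\varphi^{-1}(S\setminus\bigcup\Delta_v)$ and contains $\varphi^{-1}(S\setminus\bigcup3\Delta_v)$. Let $\Omega$ be the component of $\varphi^{-1}(S\setminus\bigcup\Delta_v)$ containing it. Then $\Omega$ is a compact planar surface. Each of its complementary disks, which we call \emph{holes}, is mapped by $\varphi$ into a single $3\Delta_v$.

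Consider the unbranched covering
\[ \mathcal Z=\{(z,w)\in\Omega\times S:g^i(w)=\varphi(z)\}\longrightarrow\Omega. \]
For $x\in\pi_n^{-1}(\Omega)$ and $l=1,2$, lift the short geodesic from $\pi_m(H_lx)$ to $\varphi(x_n)$ under $g^i$, starting at $\pi_{m+i}(H_lx)$. Its endpoint gives a point of $\mathcal Z$ over $x_n$, depending continuously on $x$. By compactness this point depends only on $x_N$, for some large $N$. So we get two maps $f^{-(N-n)}(\Omega)\to\mathcal Z$ over $\Omega$. They are branched coverings onto unions of components. Let $Z$ be the union of their images.

Each component of $Z$ is covered by a planar surface, so it is planar. Capping its boundary circles gives a sphere that is a branched cover of $S$, with at most one branch value in each hole. By the Riemann--Hurwitz formula, $Z$ has nontrivial monodromy around at most $2d'^{\,i}$ holes.

Let $Y$ be a component of the fiber product $Z\times_\Omega Z$, with its boundary circles capped. It covers $S$ with degree at most $d'^{\,2i}$, and is branched only over those holes. Hence
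\[ \operatorname{genus}(Y)-1\le d'^{\,3i}. \]
The two $w$-coordinates map the uncapped surface into an irreducible component of the curve $g^i(w_1)=g^i(w_2)$. Let $\Gamma$ be its normalization. The preimage of each $\Delta_v$ in $\Gamma$ is a union of disks, so the map extends over the caps to a continuous map $Y\to\Gamma$.

Compare the compositions $Y\to\Gamma\to S$ and $Y\to S\xrightarrow{\varphi}S$. They agree over the complement of $\bigcup3\Delta_v$, so they have the same degree. Thus the degree $k$ of $Y\to\Gamma$ satisfies $|k|\ge|\deg\varphi|/d'^{\,2i}$.

If $\Gamma$ has genus at least $2$, Kneser's inequality \cite{Kn} gives
\[ \operatorname{genus}(Y)-1\ge|k|(\operatorname{genus}(\Gamma)-1)\ge|k|, \]
and so $|\deg\varphi|\le d'^{\,5i}$. Take $M=d'^{\,5i}+1$. Then $\Gamma$ has genus at most $1$, and Lemma~\ref{genus} shows that $g^{i-1}(w_1)=g^{i-1}(w_2)$ on it.

So, for $z\in\Omega$, the whole set $E_{m+1}(z)$ lies in one sheet of $g$ over $B(\varphi(z),2\eta)$. If $E_m(z)$ meets $K$, then $z\in\Omega$.
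\end{proof}

\subsection{Many steps}

Each step may enlarge the error near a critical value, and with recurrent critical points these losses could accumulate. We avoid this by treating a block of steps at once.

\begin{lemma}\label{block}
There is $C$, depending only on $g$, with the following property. Suppose that $e_m\le\delta$, that $t\ge1$ and $t\delta$ is sufficiently small, and that $|\kappa|d^n\ge Md'^{\,m+t}$. Then
\begin{equation}\label{bound}
e_{m+s}\le\min\{\omega(Ct\delta),\,C\lambda^{-s}\}\qquad(0\le s\le t).
\end{equation}
\end{lemma}

\begin{proof}
The map $g^t$ has at most $2d't$ critical values outside $A_g$. Their distance from $A_g$ is bounded below independently of $t$. Take the union of the closed disks of radius $10\delta$ about them, and fill in its small complementary components. The result $\Sigma$ is a disjoint union of at most $2d't$ full continua, of total diameter at most $Ct\delta$. Put
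\[ Q=S\setminus(\Sigma\cup A_g),\qquad \Omega=\pi_nH_1^{-1}\pi_m^{-1}(Q). \]
The set $\Omega$ is open, and it is connected by Lemma~\ref{conn}.

For $z\in\Omega$ choose $w\in E_m(z)\cap Q$, and put $D_z=D(w,2\delta)$. This disk contains $E_m(z)$ and no critical value of $g^t$. Call $z$ \emph{$s$-simple} if $E_{m+s}(z)$ lies in one component of $g^{-s}(D_z)$. This property does not depend on $w$, and it is locally constant in $z$. So it holds at all points of $\Omega$ or at none.

\smallskip
\emph{If the points of $\Omega$ are $s$-simple, then \eqref{bound} holds for $s$.} For $z\in\Omega$, the bound on $\|E_{m+s}(z)\|$ comes from Lemma~\ref{shrink}. For $z\notin\Omega$, the set $E_m(z)$ either meets $\Sigma$ or is a point of $A_g$.

In the first case, follow a path from $z$ until it first reaches $\overline\Omega$, and prolong it slightly to end at a point $z'\in\Omega$. By continuity, the sets $E_m$ along this path stay in one component of the $3\delta$-neighborhood of $\Sigma$. They therefore lie, together with $D_{z'}$, in a disk $B=D(w,Ct\delta)$. The collection of components of $g^{-s}(B)$ that meet $E_{m+s}$ is constant along the path. At $z'$ it has one element. So Lemma~\ref{shrink} applies again.

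The second case occurs on a nowhere dense set, and the bound follows there by continuity.

\smallskip
\emph{If the points of $\Omega$ are $s$-simple and $s<t$, then they are $(s+1)$-simple.} By \eqref{bound}, Lemma~\ref{step} applies at level $m+s$. The components of $g^{-s}(\Sigma\cup A_g)$ are smaller than $K$, so this compact set does not cover $K$. Choose $y\in\NN_g$ with $y_{m+s}\in K$ and $y_m\in Q$, and put $z=\pi_nH_1^{-1}(y)\in\Omega$.

The component of $g^{-s}(D_z)$ containing $E_{m+s}(z)$ is small and meets $K$, so it lies in $2K$. By Lemma~\ref{step}, the point $z$ is $(s+1)$-simple. Hence so are all points of $\Omega$.

\smallskip
Every point of $\Omega$ is $0$-simple, and the lemma follows by induction.
\end{proof}

\begin{proposition}\label{descent}
There is $\delta_1>0$ such that for every $\eps>0$ there is $t_\eps$ with the following property. If $e_{n,m_0}\le\delta_1$, $m\ge m_0+t_\eps$ and $|\kappa|d^n\ge Md'^{\,m}$, then $e_{n,m}\le\eps$.
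\end{proposition}

\begin{proof}
Let $t(\delta)$ be the least $t$ with $C\lambda^{-t}\le\delta/2$. Then $t(\delta)=O(\log(1/\delta))$, so $t(\delta)\delta\to0$. For $\delta\le\delta_1$, with $\delta_1$ small, Lemma~\ref{block} shows that an error $\delta$ is halved after $t(\delta)$ steps. At the intermediate steps the error is at most $\omega(Ct(\delta)\delta)$. Apply this to $\delta_1,\delta_1/2,\delta_1/4,\dots$ in turn.
\end{proof}

\begin{corollary}\label{degrees}
Let $H$ be radial. Then $e_{n,m}\to0$ as $m\to\infty$, uniformly in the range $|\kappa|d^n\ge Md'^{\,m}$. Moreover, $d^p=d'^{\,q}$ for some $p,q\ge1$.
\end{corollary}

\begin{proof}
Lemma~\ref{base} gives $k,m_0$ with $e_{k,m_0}\le\delta_1$, and $e_{n,m_0}\le e_{k,m_0}$ for $n\ge k$. So the first claim follows from Proposition~\ref{descent}.

For each large $m$ take the least $n$ in the range. Then $\kappa d^n/d'^{\,m}$ is the degree of an approximation, so it is a nonzero integer of absolute value less than $Md$. Some value occurs twice.
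\end{proof}

\section{Rescalings of homeomorphisms}

Assume now that $f$ and $g$ are not exceptional, and that $H:\NN_f\to\NN_g$ is radial. By Corollary~\ref{degrees} we may pass to iterates and assume that \emph{both maps have degree $d$, and all points of $A_f$ and $A_g$ are fixed}.

Fix $\delta=\delta_0/4$, where $\delta_0$ belongs to $g$. Apply Lemma~\ref{base} with $\eps=\delta/100$. Replacing $H$ by $\hat g^{-m_0}H\hat f^k$, we assume that $k=m_0=0$. Then $\kappa=\deg\varphi_0$.

\subsection{Transverse measures}

Each fiber $\pi_n^{-1}(z)$ carries a probability measure, which gives $\pi_{n+s}^{-1}(w)$ the mass $d^{-s}\deg_w(f^s)$ for $w\in f^{-s}(z)$. It depends continuously on $z$. For $n=0$ we denote it by $\nu_z$. A degree count shows that $H$ cannot concentrate these measures.

\begin{lemma}\label{measure}
Let $\Delta=D(q,\delta)$, and let $W$ be a pullback of order $m$ of $2\Delta$ under $g$. If $\varphi_0(z)\in\frac12\Delta$, then
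\[ \nu_z\{x:\pi_m(Hx)\in W\}\le|\kappa|\,d^{-m}\deg W. \]
\end{lemma}

\begin{proof}
When $\varphi_0(x_0)\in\overline\Delta$, the point $\pi_m(Hx)$ lies in a pullback of $2\Delta$. This pullback is a locally constant function of $x$, so it depends only on $x_N$ for large $N$. Let $O$ be the open set of those $x_N$ for which $\varphi_0(x_0)\in\Delta$ and the pullback is $W$. It is a union of components of $f^{-N}\varphi_0^{-1}(\Delta)$. Hence the measure in the statement takes a constant value $\nu_V$ as $z$ varies in a component $V$ of $\varphi_0^{-1}(\Delta)$.

Take $N$ large, and let $\varphi$ be a very good approximation of $E_{N,m}$. The maps $g^m\varphi$ and $\varphi_0f^N$ are homotopic on $\overline O$ through maps that omit $q$ on $\partial O$. Also, a point $w\in g^{-m}(q)$ has all its $\varphi$-preimages in $O$ if $w\in W$, and none otherwise. Computing the two Brouwer degrees over $q$, we get
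\[ d^N\sum_V\deg(\varphi_0,V,q)\,\nu_V=\deg W\,\deg\varphi=\kappa\,d^{N-m}\deg W. \]
It remains to show that each nonzero $\deg(\varphi_0,V,q)$ has the sign of $\kappa$, and that this degree is nonzero when $V$ contains $z$.

For large $L$, choose a continuous $\psi:S\to S$ such that $\psi(y_L)$ is very close to $\pi_0(H^{-1}y)$ for all $y\in\NN_g$. Then $\varphi_0\psi$ is close to $g^L$, so $\kappa\deg\psi=d^L$. Wherever either map takes a value in $\overline\Delta$, they differ by less than one twentieth of the radius of $\Delta$. Therefore
\[ \deg\psi\cdot\deg(\varphi_0,V,q)=\deg(g^L,\psi^{-1}(V),q)\ge0, \]
since $g^L$ is holomorphic.

Suppose $z\in V$, and take $y\in H(\pi_0^{-1}(z))$. Then $\psi(y_L)\in V$ and $y_0\in\frac35\Delta$. The pullback of $\frac35\Delta$ containing $y_L$ is connected, and $\varphi_0\psi$ maps it into $\Delta$. So it lies in $\psi^{-1}(V)$. It contains a preimage of $q$, and the degree above is positive.
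\end{proof}

\subsection{Energy and equicontinuity}

\begin{proposition}\label{energy}
For all $n,m$ there is a continuous map $\bar\Theta:S\to\mathbb R^3$, smooth off a countable closed set, such that $\bar\Theta(z)$ is within $C\lambda^{-m}$ of the convex hull of $E_{n,m}(z)$, and
\[ \int_S|\nabla\bar\Theta|^2\le C\,d^{n-m}. \]
\end{proposition}

\begin{proof}
Choose disks $\Delta_j=D(q_j,\delta)$ such that the $\frac14\Delta_j$ cover $S\setminus A_g$ and the $4\Delta_j$ have bounded overlap. Take a partition of unity $\chi_j$, supported in $\frac12\Delta_j$, with $|\nabla\chi_j|\le C/\rho_g(q_j)$. Put $\xi_j=\chi_j\circ\varphi_0$. By Lemma~\ref{base}(2), the map $\varphi_0$ is periodic in logarithmic coordinates near $A^*$. Hence $\int|\nabla\xi_j|^2$ is bounded independently of $j$.

Choose a point $w(W)$ in each pullback $W$ of order $m$ of each $2\Delta_j$. For $x_0$ in the support of $\xi_j$, let $W_j(x)$ be the pullback of $2\Delta_j$ containing $\pi_m(Hx)$. Define
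\[ \Theta(x)=\sum_j\xi_j(x_0)\,w(W_j(x)), \]
and put $\Theta(x)=\pi_m(Hx)$ when $x_0\in A^*$. This map is continuous on $\NN_f$. By Lemma~\ref{shrink} it is within $C\lambda^{-m}$ of $\pi_mH$. Let $\bar\Theta(z)$ be the average of $\Theta$ over $\pi_n^{-1}(z)$.

Over each compact subset of $S\setminus A^*$, the map $\Theta$ is a smooth function of one coordinate $x_N$, with $N\ge n$. We have $\sum_j\nabla\xi_j=0$, and all the sets $W_j(x)$ contain $\pi_m(Hx)$. So in that coordinate
\[ |\nabla\Theta|^2\le C\sum_j|\nabla(\xi_j\circ f^N)|^2(\diam W_j)^2. \]
The map $\bar\Theta$ is the mean of $\Theta$ over the $d^{N-n}$ branches of $f^{-(N-n)}$. By the Cauchy--Schwarz inequality and the conformal invariance of the Dirichlet integral,
\[ \int|\nabla\bar\Theta|^2\le Cd^n\sum_j\int_S|\nabla\xi_j(z)|^2\int(\diam W_j(x))^2\,d\nu_z(x)\,dA(z). \]
By Lemma~\ref{measure}, the inner integral is at most $Cd^{-m}\Sigma_m(2\Delta_j)$. Lemma~\ref{area} completes the proof.
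\end{proof}

Fix $c\geq1$ so large that the pairs $(n,m)=(j+c,j)$ lie in the range of Corollary~\ref{degrees}, both for $H$ and for $H^{-1}$. From now on write $E_j=E_{j+c,j}$. Let $E_j'$ be the corresponding sets for $H^{-1}$. The sizes of all these sets tend to zero uniformly as $j\to\infty$.

\begin{proposition}\label{equi}
For every $\eps>0$ there is $r>0$ such that $\diam E_j(B(z,r))\le\eps$ for all $z$ and all large $j$. The same holds for $E_j'$.
\end{proposition}

\begin{proof}
We may take $\eps$ small. The maps $\bar\Theta$ for the pairs $(j+c,j)$ have bounded energy. By the length--area inequality, there is a circle $\gamma$ centered at $z$, with radius between $r$ and $\sqrt r$, whose image has length at most $C/\sqrt{\log(1/r)}$. So, for small $r$ and large $j$, the set $E_j(\gamma)$ lies in a closed disk $\Delta$ of diameter $\eps$.

The set $\pi_{j+c}H^{-1}\pi_j^{-1}(S\setminus\Delta)$ misses $\gamma$, and it is connected by Lemma~\ref{conn}. Hence $E_j$ sends either the inside or the outside of $\gamma$ into $\Delta$. We must exclude the second case.

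A point outside $A_f$ has at least two preimages under $f^3$, since $f$ has at most two totally ramified values. By compactness, when $r$ is small, every $w\in S\setminus\DD_f$ has such a preimage outside $\gamma$. In the second case, \eqref{equiv} then shows that $E_{j-3}(w)$ meets $g^3(\Delta)$ for all these $w$. So $E_{j-3}(S\setminus\DD_f)$ has small diameter.

But this set contains $J_g$ for large $j$. Indeed, the compact set $H^{-1}\pi_0^{-1}(J_g)$ misses $\hat A_f$, so it misses $\pi_n^{-1}(\DD_f)$ for large $n$. This is a contradiction.

The argument applies equally to $H^{-1}$, because composing with powers of $\hat f$ and $\hat g$ only shifts the indices.
\end{proof}

\subsection{Proof of the Main Theorem}\label{final}

Assume (3). Applying $R_1$ to each coordinate gives a map $\NN_{f^p}\to\NN_{g^q}$ that intertwines the two shifts. Its compositions with the map induced by $R_2$ are the shifts themselves, so it is a homeomorphism. This proves (2), and (2) clearly implies (1).

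Assume (1). By Proposition~\ref{radial} we are in the setting of this section. By Proposition~\ref{equi} and the Arzel\`a--Ascoli argument, there is an infinite set $I$ of indices $j$ along which $E_j$ and $E'_{j-c}$ converge uniformly to continuous maps $u,v:S\to S$. The map $u$ is onto. For every $x\in\NN_f$ we have
\[ \pi_j(Hx)\in E_j(x_{j+c}),\qquad f^{2c}(x_{j+c})=x_{j-c}\in E'_{j-c}(\pi_j(Hx)). \]
Passing to the limit gives
\begin{equation}\label{vu}
v\circ u=f^{2c}.
\end{equation}
If $H(\hat a)=\hat a'$, then $u(a)=a'$ and $v(a')=a$.

\medskip
\emph{Step 1. As $j,j'\to\infty$ in $I$, we have $\sup_z\|E_j(z)\cup E_{j'}(z)\|\to0$.}

By \eqref{vu}, the set $u^{-1}(A_g)$ lies in $f^{-2c}(A_f)$, so it is a finite set of centers. Outside any neighborhood of this set the claim follows from uniform convergence.

Let $u(b)=a'\in A_g$, and put $a=f^{2c}(b)$. Let $k$ and $k'$ be the local degrees of $f$ at $a$ and of $g$ at $a'$. Choose a small B\"ottcher disk $\Delta_b$ about $b$ that $u$ maps into $\DD_g$. The sets $\pi_{j+c}^{-1}(\Delta_b)$ shrink to $\hat a$. So, for large $j\in I$, the relation $H\Phi_s=\Phi_{s'}H$ gives, in B\"ottcher coordinates,
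\begin{equation}\label{scale}
E_j\big(e^{-\sigma/k^j}z\big)=e^{-s'/k'^{\,j}}E_j(z),\qquad z\in\Delta_b,
\end{equation}
where $\sigma>0$ does not depend on $j$. In particular $E_j(b)=\{a'\}$.

If $k>k'$, iterating \eqref{scale} about $k^j/\sigma$ times shows that $u$ is constant near $b$. This contradicts \eqref{vu}. The same argument for $H^{-1}$ at $\hat a'$ excludes $k<k'$. So $k=k'$.

For $j<j'$, iterating the relation for $j'$ now shows that $E_{j'}$ also satisfies the relation \eqref{scale} for $j$. Hence, for $z\in\Delta_b\setminus\{b\}$, the set $E_j(z)\cup E_{j'}(z)$ is a rescaled copy of the corresponding set at a point of a fixed annulus around $b$. Rescaling changes size by at most a bounded factor, and the claim follows.

\medskip
\emph{Step 2. The map $u$ semiconjugates an iterate of $f$ to the same iterate of $g$.}

Choose $j<j'$ in $I$ for which the supremum in Step 1 is at most $\delta_1$, and put $r=j'-j$. Consider the pair
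\[ H_1=H,\qquad H_2=\hat g^{-r}H\hat f^r. \]
For this pair, $E_{l+c,l}(z)=E_l(z)\cup E_{l+r}(z)$. So $e_{l+c,j}\le e_{j+c,j}\le\delta_1$ for all $l\ge j$. Proposition~\ref{descent} gives
\[ \sup_z\|E_l(z)\cup E_{l+r}(z)\|\to0\qquad(l\to\infty). \]
Thus $E_{l+r}\to u$ along $l\in I$. By \eqref{equiv} we have $g^r(E_{l+r}(z))\subset E_l(f^r(z))$, and therefore
\[ g^r\circ u=u\circ f^r. \]

\medskip
\emph{Step 3. The factors can be made rational.}

Let $p\ge2c$ be a multiple of $r$, and put $v_1=f^{p-2c}\circ v$. Then $v_1u=f^p$. Also $uv_1u=uf^p=g^pu$, and $u$ is onto, so $uv_1=g^p$.

For every set $O$ we have $v_1(O)=f^p(u^{-1}(O))$, and for every point $z$ we have $v_1^{-1}(z)=u(f^{-p}(z))$. So $v_1$ is open and finite-to-one. By Sto\"ilow's theorem, $v_1=P_2\circ\theta$, with $P_2$ rational and $\theta$ a homeomorphism.

The continuous map $P_1=\theta\circ u$ satisfies $P_2P_1=f^p$. It is therefore holomorphic off a finite set, and hence rational. Finally,
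\[ \theta g^p\theta^{-1}=P_1P_2. \]
Apply Theorem~\ref{rigid}, after a complex conjugation if $\theta$ reverses orientation. We obtain a M\"obius or anti-M\"obius map $\mu$ with $\mu g^p\mu^{-1}=P_1P_2$. The maps $R_1=\mu^{-1}P_1$ and $R_2=P_2\mu$ satisfy (3). \qed

\medskip
The theorem applies to the regular leaf spaces of \emph{convex cocompact} maps, that is, maps with no parabolic cycle and no recurrent critical point in the Julia set. For these maps $\RR_f=\NN_f\setminus\hat A_f$; see \cite[\S3]{LM}.

\begin{corollary}
Let $f$ and $g$ be centered, convex cocompact and not exceptional. Then $\RR_f$ and $\RR_g$ are homeomorphic if and only if condition (3) of the Main Theorem holds.
\end{corollary}

\begin{proof}
Homeomorphisms of natural extensions preserve the regular leaf spaces, by Proposition~\ref{cycles}. It suffices to show that a homeomorphism $h:\RR_f\to\RR_g$ extends to $\hat A_f$.

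Suppose that $N(\ell)\setminus\{\hat a\}$ is partitioned into two relatively open sets. The punctured solenoidal cone is connected, so it lies in one of them. That set contains a neighborhood of the compact solenoid at height $\ell$. It therefore meets, and hence contains, all nearby fibers of $\tau$. So the other set does not accumulate at $\hat a$.

Since $h$ is proper, it maps a small punctured $N(\ell)$ into the union of small disjoint neighborhoods of the points of $\hat A_g$. By the previous paragraph, $h$ has a limit at $\hat a$. The same holds for $h^{-1}$.
\end{proof}

For many maps the exchange of factors produces nothing new.

\begin{corollary}
Let $f$ and $g$ be as in the Main Theorem. Suppose that $f$ is a polynomial of prime degree, or that $f$ has degree $d\ge4$ and $2d-2$ distinct critical values. Then $\NN_f$ and $\NN_g$ are homeomorphic if and only if an iterate of $f$ is conjugate to an iterate of $g$ by a M\"obius or anti-M\"obius map. If $f=z^2+c$ and $g=z^2+c'$, this happens if and only if $c'=c$ or $c'=\bar c$.
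\end{corollary}

\begin{proof}
After a complex conjugation we may take $R_1$ and $R_2$ rational. In both cases every right factor of $f^p$ has the form $\mu\circ f^j$ with $\mu$ M\"obius. For polynomials this holds because a right factor is determined by its degree \cite{En}. The other case is a theorem of Pakovich \cite{Pa2}. So $R_1=\mu f^j$, $R_2=f^{p-j}\mu^{-1}$ and $g^q=\mu f^p\mu^{-1}$.

In the quadratic case $q=p$ and $\mu$ is affine. Uniqueness of right factors gives $\mu f\mu^{-1}=L\circ g$, where $L$ is an affine symmetry of $J_g$. Since $c'\ne0$, we have $L(z)=\pm z$ by \cite{Be}. The map $-g$ is conjugate to $g$, so $f$ and $g$ are conjugate.
\end{proof}

Our proof does not cover disconnected Julia sets, indifferent cycles, or the infinitely renormalizable maps of \cite{CK}. Connectivity of the Julia set is needed for centering and for Lemma~\ref{conn}. Exponential shrinking is used to halve the error in Proposition~\ref{descent}, to bound the sums in Lemma~\ref{area}, and through Theorem~\ref{rigid}.

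\end{document}
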